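\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sP}{\sigma_{\mathcal{P}}}
\newcommand{\Var}{\mathrm{Var}}
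\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\NV}{\mathrm{NV}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\pa}{\mathrm{par}}
\newcommand{\norm}[1]{\lVert#1\rVert}

\begin{document}

\title{Stealthy and hyperuniform point processes on symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 60G55, 43A90. Secondary: 60G57, 11K38}
\keywords{Hyperuniformity, stealthy point processes, symmetric spaces, Bartlett spectral measure, vector balancing}

\begin{abstract}
We prove that every Riemannian symmetric space of non-compact type carries, at every intensity, a stealthy invariant point process which is a factor of a Poisson process. Its Bartlett spectral measure is absolutely continuous and vanishes on a ball of frequencies whose radius has the largest possible order at high intensity. More generally, every non-negative $C^2$ function with the necessary symmetries is, at low frequencies, the exact structure factor of such a process. We also prove that invariant point processes with number variance of smaller order than the volume exist if and only if the rank is at least two. The main tool is a measure-valued martingale which collapses a bounded random density to unit point masses without changing its low frequencies. It is driven by an equivariant vector balancing theorem.
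\end{abstract}

\maketitle

\section{Introduction}

A point process is \emph{hyperuniform}, in the sense of Torquato and Stillinger \cite{TS}, if its density fluctuates less on large scales than that of a Poisson process. It is \emph{stealthy} if the low frequencies are absent from its fluctuations altogether. In Euclidean space every lattice has both properties. Bj\"orklund and Byl\'ehn extended these notions to hyperbolic spaces in \cite{BB1}, and developed the underlying spectral theory for all commutative spaces in \cite{BB2}. In negative curvature the familiar Euclidean constructions break down, and they point out that their theory is left with almost no examples.

In this paper we solve the existence problem on all symmetric spaces of non-compact type, for the spectral as well as the geometric notion of hyperuniformity. The processes that we construct are disordered in a strong sense, being equivariant functions of a Poisson process.

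\subsection{Stealthy point processes}

Let $X=G/K$ be a Riemannian symmetric space of non-compact type and dimension $d$, where $G$ is the identity component of the isometry group and $K$ is the stabilizer of a point $x_o$. Let $m_X$ be the Riemannian volume. All random measures are assumed to be $G$-invariant and locally square-integrable, and point processes have positive intensity. By \cite[Theorem 1.1]{BB2}, a random measure $\eta$ has a \emph{Bartlett spectral measure} $\sigma_\eta$ on the space $\cS^+$ of positive-definite spherical functions, determined by
\[
\Var(\eta(f))=\int_{\cS^+}|\widehat f(\omega)|^2\,d\sigma_\eta(\omega)
\]
for bounded, compactly supported, radial (that is, $K$-invariant) functions $f$. Here $\widehat f$ is the spherical transform. The Poisson process of intensity $\iota$ has spectral measure $\iota\sP$, where the Plancherel measure $\sP$ lives on the principal series $\{\omega_\lambda:\lambda\in\fa^*\}$. If $\eta$ has intensity $\iota$ and $\sigma_\eta=\iota S\sP$, we call $S$ the \emph{structure factor} of $\eta$.

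We say that $\eta$ is \emph{spectrally hyperuniform} if $\sigma_\eta$ is concentrated on the principal series and $\sigma_\eta(|\lambda|\le t)=o(\sP(|\lambda|\le t))$ as $t\to0^+$. It is \emph{stealthy with gap $\Lambda>0$} if $\sigma_\eta$ is concentrated on $\{\omega_\lambda:\lambda\in\fa^*,\,|\lambda|\ge\Lambda\}$. On real hyperbolic space $\bH^d$ these are the definitions of \cite{BB1}, and the first is equivalent to heat kernel hyperuniformity \cite{BB2}.

The only spectrally hyperuniform point process on a hyperbolic space recorded in \cite{BB2} is a random lattice orbit in $\bH^2$, coming from a surface of Jenni \cite{Je}. Independently perturbed lattice orbits and the zeros of the standard hyperbolic Gaussian analytic function are shown in \cite{BB1,BB2} not to be examples. In rank one, further periodic examples can be obtained by lifting designs \cite{GG} from a compact quotient, but these have pure point spectrum and require a large intensity.

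\medskip
\noindent\textbf{Question}: \textit{Does $X$ carry spectrally hyperuniform, or even stealthy, point processes with continuous spectrum? Do they exist at every intensity?}
\medskip

We answer both parts affirmatively. A \emph{Poisson factor} is an equivariant measurable function of a marked Poisson process on $G$, see Subsection \ref{ss:nets}. Poisson factors are invariant and mixing.

\begin{theorem}\label{T:stealthy}
There are constants $c,\kappa>0$, depending only on $X$, such that for every $\iota>0$ there is a simple point process on $X$ of intensity $\iota$ which is a Poisson factor, has a locally bounded structure factor, and is stealthy with gap
\[
\Lambda(\iota):=c\min\{\iota^{1/d},\iota^{\kappa}\}.
\]
\end{theorem}

At high intensity this gap is optimal up to the constant, and at low intensity it has to shrink. We do not determine the optimal rate as $\iota\to0^+$.

\begin{proposition}\label{P:optimal}
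Let $\Lambda^*(\iota)$ be the supremum of the gaps of all stealthy point processes on $X$ of intensity $\iota$. Then $\Lambda^*(\iota)\le C\iota^{1/d}$ for $\iota\ge1$, where $C=C(X)$, and $\Lambda^*(\iota)\to0$ as $\iota\to0^+$.
\end{proposition}

\subsection{Prescribing the structure factor}

It is proved in \cite{BB2} that every sufficiently regular measure on $\cS^+$ is the spectral measure of a Gaussian random distribution. At low frequencies we can replace the distribution by a point process. Note that a structure factor is always even and Weyl invariant as a function on $\fa^*$.

\begin{theorem}\label{T:prescribed}
Let $\phi:\fa^*\to\R$ be even, Weyl invariant and locally Lipschitz. For every $\iota>0$ there are $\Lambda_\phi(\iota)>0$ and a simple point process of intensity $\iota$ which is a Poisson factor and has a structure factor satisfying
\[
S(\lambda)=\phi(\lambda)^2,\qquad|\lambda|<\Lambda_\phi(\iota).
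\]
Moreover, $\Lambda_\phi(\iota)\to+\infty$ as $\iota\to+\infty$.
\end{theorem}

This covers all non-negative $C^2$ functions with the two symmetries, since their square roots are locally Lipschitz. Both Theorems are consequences of the following exact sampling theorem, which is our main result.

\begin{theorem}\label{T:sampling}
Let $\iota>0$ and let $F$ be an invariant measurable random function on $X$ with $\iota/2\le F\le2\iota$. Then there is a simple point process $\eta$, which is an equivariant function of $F$ and an independent marked Poisson process, such that $\E(\eta\mid F)=Fm_X$ and
\[
\sigma_\eta=\sigma_{Fm_X}+S_o\,\sP,
\]
where $S_o\ge0$ is locally bounded and vanishes for $|\lambda|<\Lambda(\iota)$. Moreover, there are deterministic $r,n<+\infty$ such that every ball of radius $r$ contains between $1$ and $n$ points of $\eta$.
\end{theorem}

Theorem \ref{T:stealthy} is the case $F=\iota$.

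\subsection{Geometric hyperuniformity and rank}

The original definition of hyperuniformity concerns the \emph{number variance} $\NV_\eta(r)=\Var(\eta(B_r))$, where $B_r=B_r(x_o)$ is the closed metric ball. A point process is \emph{geometrically hyperuniform} if
\[
\lim_{r\to+\infty}\frac{\NV_\eta(r)}{m_X(B_r)}=0.
\]
There are no such processes on real hyperbolic spaces \cite{BB1}. Related obstructions were found for regular trees by Byl\'ehn \cite{By} and for determinantal processes on hyperbolic spaces by Lazag \cite{La}. Since a ball in a non-amenable space has a fixed proportion of its volume near its boundary, one might expect the same on every $X$. The obstruction turns out to be special to rank one.

\begin{theorem}\label{T:rank}
The space $X$ carries a geometrically hyperuniform point process if and only if its rank is at least two. In that case there is one of every intensity which is simple, spectrally hyperuniform and a Poisson factor.
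\end{theorem}

The reason is that large balls only detect the frequencies on a single line in $\fa^*$, and a structure factor can be made to vanish along any closed null set. The latter holds in the full generality of \cite{BB2}, which includes regular trees and Bruhat--Tits buildings.

\begin{theorem}\label{T:null}
Let $X=G/K$ be any non-compact proper metric commutative space, let $Z\subset\cS^+$ be closed with $\sP(Z)=0$, and let $\iota>0$. There is a point process of intensity $\iota$ which is a Poisson factor and has a bounded structure factor $S$ with the following property: for every $\delta>0$, each compact subset of $Z$ has a neighbourhood on which $S\le\delta$ almost everywhere. The process is simple if $m_X$ has no atoms.
\end{theorem}

\subsection{The method and related work}

In Euclidean space, suppression of low frequencies to any finite order can be achieved by matching moments in the cells of a partition, see \cite{GJT,LK,Bj2} and also \cite{KLLY}. Stealthy processes with a continuous spectral component were recently constructed by Bj\"orklund \cite{Bj1} from lattice-induced actions. On our spaces there is a new difficulty. The spherical transform of an integrable function is holomorphic in a tube, so no frequency cut-off has an integrable kernel. An attempt to remove the low frequencies of a small bounded error therefore produces an unbounded correction, which a positive measure cannot absorb.

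We avoid ever creating such an error. We cut $Fm_X$ into packets of mass one and divide them into two teams. Each packet of one team is replaced by one of its two halves, according to a random sign. The packets of the other team are tilted slightly, so as to cancel the effect on the low frequencies exactly. The teams take turns, and in the limit every packet is a point. Each step is a linear problem in $L^2(X)$, where cut-offs are harmless.

For independent signs the tilts would be unbounded. We need signs with square root cancellation at all places and on all scales, chosen equivariantly, and these are provided by Theorem \ref{T:balance}. For finite systems much stronger balancing results are known, notably the recent solution of the Koml\'os problem \cite{GFL}. We do not use them, and without amenability they do not yield invariant signs by averaging.

Rounding by steps that preserve linear constraints goes back to Beck--Fiala \cite{BF} and Lovett--Meka \cite{LM}, and collapsing a measure along a martingale is the idea of Eldan's stochastic localization \cite{El}. Our treatment of dangerous constraints is inspired by Beck \cite{Be}. The use of a one-ended forest to make cell masses integral appears in \cite{Bj2}.

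\subsection{Structure of the paper}

Section \ref{S:prelim} collects preliminaries. The balancing theorem is proved in Section \ref{S:balance}, and local estimates for band-limited functions and forms in Section \ref{S:band}. We combine them in Section \ref{S:sampling} to prove Theorem \ref{T:sampling}. Theorem \ref{T:prescribed} and Proposition \ref{P:optimal} are proved in Section \ref{S:prescribed}. Theorems \ref{T:rank} and \ref{T:null} are proved in Section \ref{S:geometric}, which depends only on Section \ref{S:prelim}.

\section{Spectral measures and Poisson factors}\label{S:prelim}

We recall some spherical analysis, record a comparison principle for spectral measures, and construct the random nets used later. The letter $C$ denotes constants depending only on $X$ unless told otherwise, and $\norm{\cdot}$ is a Hilbert space norm or an operator norm.

\subsection{Spherical functions}

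Our reference is \cite[Chapter IV]{He}. Let $G=NAK$ be an Iwasawa decomposition, $\fa$ the Lie algebra of $A$, $l=\dim\fa$ the rank, and $\rho\in\fa^*$ the half sum of the positive roots with multiplicities. Define $\cA(x)\in\fa$ by $x\in N\exp(\cA(x)).x_o$. The spherical functions are
\begin{equation}\label{E:HC}
\omega_\lambda(x)=\int_K\e^{(\rho+i\lambda)(\cA(k^{-1}.x))}\,dm_K(k),\qquad\lambda\in\fa^*_{\mathbb C}.
\end{equation}
For real $\lambda$, the integrand is an eigenfunction of the non-negative Laplacian $\Delta$ with eigenvalue $|\rho|^2+|\lambda|^2$. The Plancherel measure is a multiple of $|\mathbf c(\lambda)|^{-2}d\lambda$, and the Gindikin--Karpelevich formula gives
\begin{equation}\label{E:planch}
|\mathbf c(\lambda)|^{-2}\le C|\lambda|^2(1+|\lambda|)^d.
\end{equation}
Volumes of balls satisfy
\begin{equation}\label{E:vol}
C^{-1}r^d\le m_X(B_r)\le Cr^d\e^{Cr},\qquad m_X(B_r)\sim C r^{(l-1)/2}\e^{2|\rho|r}\quad(r\to+\infty).
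\end{equation}
A radial function $h$ is identified with the $G$-invariant kernel $h(x,y)$ for which $h(x_o,y)=h(y)$.

\subsection{Comparing spectral measures}

By \cite[Section 3]{BB2}, the difference $\zeta$ of two jointly invariant random measures also has a spectral measure $\sigma_\zeta$. We will estimate variances for real test functions. All our random measures and operators are real, so the estimates extend to complex test functions.

\begin{lemma}\label{L:compare}
Let $X$ be a commutative space and let $\sigma_1,\sigma_2$ be positive Radon measures on $\cS^+$ with $\int|\widehat f|^2d\sigma_1\le\int|\widehat f|^2d\sigma_2<+\infty$ for all radial $f\in C_c(X)$. Then $\sigma_1\le\sigma_2$. On a symmetric space it suffices to consider smooth $f$.
\end{lemma}

\begin{proof}
Apply the hypothesis to $f*h$ with radial $h\in C_c(X)$. The transforms $\widehat h$ are dense in $C_0(\cS^+)$, so $|\widehat f|^2\sigma_1\le|\widehat f|^2\sigma_2$. The open sets $\{\widehat f\ne0\}$ cover $\cS^+$.
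\end{proof}

\subsection{Random nets}\label{ss:nets}

A \emph{marked Poisson process} is a Poisson process on the product of $(G,m_G)$ with a standard $\sigma$-finite measure space, where $G$ acts on the first factor. Countably many independent marked Poisson processes form a single one. We let every point carry an infinite supply of independent uniform \emph{labels}, and we use fresh labels for every random choice.

\begin{lemma}\label{L:net}
For every $a>0$ the following can be constructed jointly as a Poisson factor:
\begin{enumerate}
\item a set $V\subset X$ whose points are at least $a$ apart and such that the balls $B_a(v)$, $v\in V$, cover $X$, together with frames $g_v\in G$ satisfying $g_v.x_o=v$;
\item a map $\pa:V\to V$ without cycles such that $\dist(v,\pa(v))\le3a$ and every $v$ has finitely many preimages under the iterates of $\pa$.
\end{enumerate}
\end{lemma}

\begin{proof}
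For (1), take a Poisson process on $G\times[0,+\infty)$ and regard the second coordinate as time. Accept $(g,t)$ unless some earlier accepted $(g',t')$ has $\dist(g.x_o,g'.x_o)<a$. This is well defined, since the expected number of chains of $n$ steps from $(g,t)$, with decreasing times and steps shorter than $a$, is $(t\,m_X(B_a))^n/n!$. The projected Poisson points are dense in $X$, which gives the covering property.

For (2) we use a sparse-paths argument as in \cite{CGMT}. Join two points of $V$ if their distance is at most $3a$. Points at distance $r$ are then connected by a path with at most $r/a+1$ edges. Let $V_n$ be a maximal $2^na$-separated subset of $V$, chosen greedily by labels, with $V_0=V$. For each $v\in V_n$ choose by labels a shortest path to $V_{n+1}$, and let $Y_n\supset V_n$ be the set of vertices on these paths. By the mass transport principle, $Y_n$ has intensity at most $(2^{n+1}+2)/m_X(B_{2^{n-1}a})$. This is summable, so every $v\in V$ has a largest index $n(v)$ with $v\in Y_{n(v)}$.

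Since $v\notin V_{n(v)+1}$, it has a neighbour in $Y_{n(v)}$ that is closer to $V_{n(v)+1}$ in the graph. Let $\pa(v)$ be the one with the smallest label. When passing from $v$ to $\pa(v)$, either $n(v)$ increases, or it stays the same and the graph distance to $V_{n(v)+1}$ decreases. Hence there are no cycles, and the chains ending at a given vertex have bounded length.
\end{proof}

\section{Equivariant vector balancing}\label{S:balance}

In this Section we construct random signs which behave like independent ones, except that a given family of linear forms never has a large deviation. Finite systems are treated in Subsection \ref{ss:finite} by a construction that breaks the symmetry. In Subsection \ref{ss:infinite} we apply it only to rare finite clusters.

The geometric input is the theorem of Lang and Schlichenmaier \cite[Section 3]{LS} that homogeneous Hadamard manifolds have finite Nagata dimension. That is, there are constants $m,c_1\ge1$ such that, for every $s>0$, the space $X$ has a cover by sets of diameter at most $c_1s$ in which every set of diameter at most $s$ meets at most $m$ members. We put $b=4c_1+2$.

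\begin{definition}
Let $R>0$ and $\beta\ge1$, and write $R_k=b^kR$ and $n_k=\exp(\beta b^k)$. An \emph{$(R,\beta)$-system} consists of a countable set $I$ of indices, each located at a point of $X$, and families $\cL_k$, $k\ge0$, of unit vectors in $\ell^2(I)$, called \emph{forms of level $k$}, such that
\begin{enumerate}
\item the support of each form of level $k$ is located in a ball of radius $R_k$;
\item each ball of radius $R_{k+1}$ contains at most $n_k$ indices;
\item each index lies in the support of at most $n_k$ forms of level $k$.
\end{enumerate}
\end{definition}

We set $\tau_k=12(\beta b^k)^{1/2}$, so that $\exp(-\tau_k^2/4)=n_k^{-36}$.

\begin{theorem}\label{T:balance}
For every $(R,\beta)$-system there are random signs $\xi\in\{\pm1\}^I$ with $\E\xi_i=0$ and $\E\xi_i\xi_j=0$ for $i\ne j$, such that almost surely
\[
|\langle\ell,\xi\rangle|\le(2m+1)\tau_k\qquad\text{for all }k\ge0\text{ and }\ell\in\cL_k.
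\]
They are a measurable function of the system and of independent labels on $I$, and this function commutes with isomorphisms of systems.
\end{theorem}

In particular, $\langle y,\xi\rangle$ converges in mean square for every $y\in\ell^2(I)$, with mean zero and variance $\norm{y}^2$.

\subsection{Finite systems}\label{ss:finite}

\begin{lemma}\label{L:finite}
For every finite $E\subset I$ there is a probability measure on $\{\pm1\}^E$ under which, extending $\xi$ by zero to $I$,
\begin{enumerate}
\item $\E\exp\langle y,\xi\rangle\le\exp\norm{y}^2$ for all $y\in\R^E$;
\item $\E\xi_i=0$ and $\E\xi_i\xi_j=0$ for $i\ne j$;
\item $|\langle\ell,\xi\rangle|\le m\tau_k$ for all $k\ge0$ and $\ell\in\cL_k$, almost surely.
\end{enumerate}
\end{lemma}

\begin{proof}
We first construct increasingly coarse partitions $\cP_k$ of $E$ into blocks of diameter at most $R_{k+1}$, starting from the partition $\cP_{-1}$ into singletons. Given $\cP_{k-1}$, choose a base point in each block and take a Nagata cover with $s=4R_k$. Assign each block to a member of the cover containing its base point, and merge the blocks assigned to the same member. The new blocks have diameter at most $(4c_1+2)R_k=R_{k+1}$, and so have at most $n_k$ elements. The base points of the old blocks meeting the support of a form of level $k$ make up a set of diameter at most $4R_k$. Hence this support meets at most $m$ blocks of $\cP_k$.

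Put $\alpha_{-1}=1/2$ and $\alpha_k=\alpha_{k-1}/(1-2^{-k-2})$, so that $\alpha_k\le1$. Put $r_{-1}=1$ and $r_k=r_{k-1}+\lceil\log_2n_k\rceil$, so that $2^{r_k}\le n_k^5$. For each $P\in\cP_k$ we construct a probability measure $\mu_P$ on $\{\pm1\}^P$ and a subgroup $\cG_P$ of $\{\pm1\}^P$ with the following properties. The group has a list of $r_k$ generators beginning with the constant $-1$, it separates the points of $P$, and it preserves $\mu_P$. Moreover, $\E\exp\langle y,\xi\rangle\le\exp(\alpha_k\norm{y}^2)$ under $\mu_P$. For singletons we take the uniform measure and the full group.

Let $P\in\cP_k$ with $k\ge0$, and let $\mu$ be the product of the measures of its sub-blocks in $\cP_{k-1}$. For $j\le r_{k-1}$, let the $j$th generator of $\cG_P$ be the concatenation of the $j$th generators of the sub-blocks. Add $\lceil\log_2n_k\rceil$ generators which are constant on the sub-blocks and separate them from each other. The resulting group separates points and preserves $\mu$. Consider the $\cG_P$-invariant event
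\[
\mathcal E=\big\{\xi:|\langle\ell|_P,\chi\xi\rangle|\le\tau_k\text{ for all }\ell\in\cL_k,\ \chi\in\cG_P\big\}.
\]
At most $n_k^2$ forms of level $k$ meet $P$, so Chernoff's bound gives $\mu(\mathcal E^c)\le2n_k^{7}n_k^{-36}\le2^{-k-2}$. Let $\mu_P$ be $\mu$ conditioned on $\mathcal E$. It is $\cG_P$-invariant, in particular symmetric, and
\[
\int(\cosh\langle y,\xi\rangle-1)\,d\mu_P\le\frac{\exp(\alpha_{k-1}\norm{y}^2)-1}{\mu(\mathcal E)}\le\exp(\alpha_k\norm{y}^2)-1
\]
by convexity. This completes the induction.

Finally take $k$ with $\tau_k^2\ge|E|$ and form the product of the measures $\mu_P$, $P\in\cP_k$. It satisfies (1), and (2) follows from the invariance under the groups $\cG_P$. Conditioning only shrinks supports, so (3) holds for the levels up to $k$. For higher levels it follows from the Cauchy--Schwarz inequality.
\end{proof}

The measures satisfying (1)--(3) form a non-empty compact convex subset of a simplex. We let $\pi_E$ be its element of least Euclidean norm. This choice is measurable and does not depend on the covers used above.

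\subsection{Proof of Theorem \ref{T:balance}}\label{ss:infinite}

Give each index $i$ two labels $t_i,U_i$. For a finite set $\Omega\subset I$, we define the \emph{run on $\Omega$} as follows, starting from $\xi=0$. At any moment, call $i\in\Omega$ \emph{free} if $\xi_i=0$, and call $\ell\in\cL_k$ \emph{dangerous} if $|\langle\ell,\xi\rangle|>\tau_k$. Link two free indices if they lie in the support of a common dangerous form. Visit the indices $i\in\Omega$ in the order of the times $t_i$. If $i$ is free when visited, assign signs with law $\pi_E$ to its whole connected component $E$, using $U_i$ and the ordering of $E$ by times. Let $\xi^\Omega$ be the result. We condition on the times in what follows.

When a form of level $k$ first becomes dangerous, its absolute value is at most $(m+1)\tau_k$. Its value can change only once more, since all its remaining free indices are assigned together. Thus
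\begin{equation}\label{E:runbound}
|\langle\ell,\xi^\Omega\rangle|\le(2m+1)\tau_k.
\end{equation}
By Lemma \ref{L:finite}(2), the quantities $\xi_i$ and $\xi_i\xi_j$, $i\ne j$, are martingales during the run, so they have mean zero.

We claim that for forms $\ell_1,\dots,\ell_q$ with disjoint supports and levels $k_1,\dots,k_q$,
\begin{equation}\label{E:danger}
\bP(\text{each }\ell_j\text{ is dangerous at some moment})\le\prod_{j=1}^q2n_{k_j}^{-36}.
\end{equation}
Fix signs $\epsilon_1,\dots,\epsilon_q$. Before each step, let $y$ be the sum of $\frac12\epsilon_j\tau_{k_j}\ell_j$ over those $j$ for which $\ell_j$ has not yet been dangerous. By Lemma \ref{L:finite}(1), the product over the steps of $\exp(\langle y|_E,\xi|_E\rangle-\norm{y|_E}^2)$ is a supermartingale. Suppose that each $\ell_j$ becomes dangerous, and does so first with sign $\epsilon_j$. Since every index is assigned only once, the final value of the product is then at least $\prod_j\exp(\tau_{k_j}^2/2-\tau_{k_j}^2/4)$. Markov's inequality and a sum over the signs prove \eqref{E:danger}.

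We now compare the runs on two sets $\Omega,\Omega'$, with the same labels. Fix $i\in I$ and assume that both sets contain the set $\Omega(i,n)$ of indices within distance $nR$ of $i$. Call a form \emph{marked} if it is dangerous at some moment in one of the runs. Let $\cC$ consist of $i$ and all indices that can be reached from $i$ through a chain of supports of marked forms.

If $\cC\subset\Omega(i,n)$, then the runs agree on $\cC$ at all times, by induction. Indeed, a step started outside $\cC$ does not affect $\cC$. A form which meets $\cC$ and is currently dangerous in one run is supported in $\cC$, and hence is currently dangerous in both. So a step started in $\cC$ has the same component and the same outcome in both runs.

If $\cC\not\subset\Omega(i,n)$, take a shortest chain of marked forms $\ell_1,\dots,\ell_q$ leading from $i$ out of $\Omega(i,n)$. Non-consecutive forms in the chain have disjoint supports, and the levels satisfy $\sum_j2b^{k_j}\ge n$, so that $\prod_jn_{k_j}^2\ge\e^n$. There are at most $\prod_jn_{k_j}^2$ possible chains with given levels. For a fixed chain, specify for each form a run in which it is dangerous, and divide the forms into four classes according to this run and the parity of $j$. Apply \eqref{E:danger} to each class and take the geometric mean of the four bounds. This shows that the whole chain is marked with probability at most $2^q\prod_j(2n_{k_j}^{-36})^{1/4}\le\prod_j4n_{k_j}^{-9}$. Therefore
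\[
\bP\big(\xi_i^\Omega\ne\xi_i^{\Omega'}\big)\le\e^{-n}\sum_{q\ge1}\Big(\sum_{k\ge0}4n_k^{-5}\Big)^q\le\e^{-n}.
\]
By the Borel--Cantelli Lemma, $\xi_i=\lim_n\xi_i^{\Omega(i,n)}$ exists almost surely, and this definition commutes with isomorphisms. The same estimate shows that $\xi^\Omega\to\xi$ coordinatewise in probability along any exhaustion of $I$. The bound \eqref{E:runbound} and the moment identities pass to the limit. \qed

\section{Band-limited functions and forms}\label{S:band}

In this Section we show that a function or form of low frequency is, on the scale of the point spacing, close to a model without critical points. At high intensity the models are linear functions. At low intensity they are multiples of a positive eigenfunction.

\subsection{The two regimes}

Given $\iota>0$, define $a>0$ by
\[
\iota\,m_X(B_{a/2})=12,
\]
and let $V$ be a net as in Lemma \ref{L:net}. The frame $g_v$ determines normal coordinates centred at $v$. Let $Q_v$ be the cube $[-4a,4a]^d$ in these coordinates and let $B_v=B_{4a\sqrt d}(v)\supset Q_v$. We take a parameter $0<\eps<1/(4\sqrt d)$, put $\Lambda=\eps/a$, and work in one of two regimes.

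\smallskip
\noindent\textbf{The dense regime}: Here $\Lambda\ge1+2|\rho|$. We let $\cH$ be the space of square-integrable real $1$-forms and $D^2$ the Hodge Laplacian. We put $Jf=\dd f$ for functions $f$, and $\partial u=u$ for forms $u$. The notation $x\lesssim y$ means $x\le Cy$.

\smallskip
\noindent\textbf{The sparse regime}: Here $\Lambda\le1$ and $a\ge a_o$, where $a_o=a_o(X)>0$ will be fixed once the dense regime has been treated. We let $\cH=L^2(X)$ and $D^2=\Delta-|\rho|^2$. We put $Jf=f$ and $\partial u=\dd u$. The notation $x\lesssim y$ means $x\le\e^{Ca}y$.

\smallskip
In both regimes $D\ge0$ and $\partial Jf=\dd f$. The implied constants never depend on $\eps$, and ``$\eps$ is small'' means that $1/\eps$ exceeds a suitable quantity $\lesssim1$. The coordinates at $v$ are bi-Lipschitz with constant $\lesssim1$ on the $1$-neighbourhood of $B_v$, and each point lies in $\lesssim1$ of the balls $B_v$. We write
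\[
|u|_v=\sup_{B_v}(|u|+|\partial u|),\qquad\norm{u}_*=\norm{(1+D^2/\Lambda^2)^du},
\]
and we call $u\in\cH$ \emph{band-limited} if it lies in the spectral subspace $\{D\le2\Lambda\}$.

\subsection{Local estimates}

\begin{lemma}\label{L:local}
In both regimes the following hold.
\begin{enumerate}
\item $a^d\sum_v|u|_v^2\lesssim\norm{u}_*^2$ whenever $\norm{u}_*<+\infty$.
\item If $u$ is band-limited, then $a^{d/2}|u|_v\lesssim\eps\norm{u}$ for all $v\in V$.
\item If $u$ is band-limited, then there are smooth functions $h_v$ on $B_v$ with
\[
|Jh_v|_v\lesssim\inf_{B_v}|\dd h_v|\qquad\text{and}\qquad a^d\sum_v|u-Jh_v|_v^2\lesssim\eps^2\norm{u}^2.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the dense regime. After multiplying lengths by $\Lambda\ge1$, the unit balls have uniformly bounded geometry. Interior elliptic regularity and the Sobolev embedding thus give
\[
|u(x)|^2+\Lambda^{-2}|\nabla u(x)|^2\le C\Lambda^d\sum_{j=0}^d\int_{B_{1/\Lambda}(x)}|(D/\Lambda)^{2j}u|^2\,dm_X.
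\]
Since $(a\Lambda)^{d/2}\le\eps$, this proves (2). Each point lies within distance $1/\Lambda$ of at most $C(a\Lambda)^{-d}$ balls $B_v$, so
\[
a^d\sum_v\sup_{B_v}\big(|u|^2+\Lambda^{-2}|\nabla u|^2\big)\le C\norm{u}_*^2,
\]
which proves (1). Let $h_v$ be the linear function of the coordinates at $v$ with $\dd h_v(v)=u(v)$. Then
\[
|u-\dd h_v|_v\le Ca\sup_{B_v}(|u|+|\nabla u|)\le C\eps\sup_{B_v}(|u|+\Lambda^{-1}|\nabla u|),
\]
and (3) follows because $\norm{u}_*\le5^d\norm{u}$ for band-limited $u$.

In the sparse regime we use the interior estimate at unit scale,
\begin{equation}\label{E:elliptic}
|u(x)|^2+|\dd u(x)|^2\le C\sum_{j=0}^d\int_{B_1(x)}|(\Delta-|\rho|^2)^ju|^2\,dm_X.
\end{equation}
The $1$-neighbourhoods $B_v'$ of the balls $B_v$ overlap $\lesssim1$ times, which gives (1). If $u$ is band-limited, then by \eqref{E:planch} and the Cauchy--Schwarz inequality,
\[
\sup|u|^2\le\sP(|\lambda|\le2\Lambda)\norm{u}^2\le C\Lambda^3\norm{u}^2.
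\]
Applying this to the functions $D^{2j}u$ and using \eqref{E:elliptic} proves (2), as $\Lambda\lesssim\eps$.

For (3), let $\Phi=\exp\rho(\cA(\cdot))$. It satisfies $\Delta\Phi=|\rho|^2\Phi$ and $|\dd\log\Phi|=|\rho|$, and hence $\Delta\log\Phi=2|\rho|^2$. Integration by parts gives
\[
\norm{\Phi\,\dd(u/\Phi)}^2=\norm{\dd u-u\,\dd\log\Phi}^2=\norm{\dd u}^2-|\rho|^2\norm{u}^2\le4\Lambda^2\norm{u}^2.
\]
On $B_v'$ the function $\Phi$ varies by a factor $\lesssim1$. The Euclidean Poincar\'e inequality, applied to $u/\Phi$ in the coordinates at $v$, therefore yields a constant multiple $h_v$ of $\Phi$ with
\[
\norm{u-h_v}_{L^2(B_v')}\lesssim\norm{\Phi\,\dd(u/\Phi)}_{L^2(B_v')}.
\]
For $j\ge1$ we have $(\Delta-|\rho|^2)^j(u-h_v)=D^{2j}u$ and $\norm{D^{2j}u}\le C\Lambda\norm{u}$. Applying \eqref{E:elliptic} to $u-h_v$ and summing over $v$ gives the second estimate in (3). The first holds since $|\dd h_v|=|\rho||h_v|$.
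\end{proof}

\section{From random densities to point processes}\label{S:sampling}

We now prove Theorem \ref{T:sampling}. The density is cut into packets in Subsection \ref{ss:packets}. In Subsections \ref{ss:frame} and \ref{ss:step} we show that one family of packets can compensate for a random change of another, and in Subsection \ref{ss:iterate} we iterate. The net $V$ and its labels are independent of $F$. We will choose constants $H,M,N\lesssim1$ in this order, and $\eps$ last.

\subsection{Packets of mass one}\label{ss:packets}

Let $N_o\lesssim1$ be a deterministic bound for the overlap of the cubes $Q_v$, and let $W_v$ be the Voronoi cell of $v$, so that $B_{a/2}(v)\subset W_v\subset B_a(v)$ and $W_v\subset Q_v\cap Q_{\pa(v)}$. Put
\[
F'=F-\frac{\iota}{4N_o}\sum_v\chi_{Q_v}\ge\frac\iota4,\qquad m_v=\int_{W_v}F'\,dm_X\ge3.
\]
For numbers $z_v\in[0,1)$, consider the functions
\[
F_v=\frac{\iota}{4N_o}\chi_{Q_v}+\Big(1-\frac{z_v}{m_v}\Big)F'\chi_{W_v}+\sum_{v':\,\pa(v')=v}\frac{z_{v'}}{m_{v'}}F'\chi_{W_{v'}}.
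\]
Almost everywhere we have $\sum_vF_v=F$, and $F_v$ vanishes outside $Q_v$ and lies between $\iota/(4N_o)$ and $2\iota$ on $Q_v$. By Lemma \ref{L:net}(2), the $z_v$ can be chosen recursively, in a unique way, so that each $q_v=\int F_v\,dm_X$ is an integer. Note that $2\le q_v\lesssim1$.

We place $q_v$ numbered \emph{particles} at $v$, each carrying the probability measure $q_v^{-1}F_vm_X$. These measures add up to $Fm_X$. In the coordinates at $v$, each has a Lebesgue density whose supremum on $Q_v$ is at most $H_o\lesssim1$ times its infimum. We put $H=2H_o$. By a \emph{box at $v$} we mean a closed axis-parallel box in $Q_v$.

\begin{definition}
A \emph{packet of scale $s$ at $v$} is a probability measure on a box at $v$ with side lengths in $[s/(2H),s]$, having a Lebesgue density whose supremum on the box is at most $H$ times its infimum.
\end{definition}

The initial measures are packets of scale $8a$. The coordinate map $X\to\R^d$ is $1$-Lipschitz, so a packet of scale $s$ gives mass at most $H(4Hr/s)^d$ to any ball of radius $r$. A box with sides at most $s$ has Riemannian diameter at most $H's$, where $H'\lesssim1$. We can thus fix $2\le M\lesssim1$ such that
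\begin{equation}\label{E:M}
\nu\big(B_{2H's/M}(x)\big)\le\tfrac12\qquad\text{for all packets $\nu$ of scale $s$ and all }x\in X.
\end{equation}

\subsection{A sampling inequality}\label{ss:frame}

Let $\gamma$ be a signed measure of total mass zero and total variation at most $2$, on a box at $v$ with centre $y_o$ and sides at most $Ms$. We define
\[
[u,\gamma]=\int\Big(\int_{y_o}^y\partial u\Big)d\gamma(y),
\]
where the inner integral is taken along the coordinate segment. Then
\begin{equation}\label{E:pairing}
|[u,\gamma]|\lesssim s|u|_v\qquad\text{and}\qquad[Jf,\gamma]=\gamma(f).
\end{equation}

Given a packet $\nu$ of scale $s$, divide its box into $N^d$ congruent sub-boxes $p$. Let $\theta_p$ be the product of tent functions of height one which is supported on $p$, and put $\nu^p=\theta_p\nu/\nu(\theta_p)$. We have
\begin{equation}\label{E:tent}
\nu(\theta_p)\ge H^{-1}(2N)^{-d},\qquad\Lip(\theta_p)\le4\sqrt d\,HN/s.
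\end{equation}

In this Subsection and the next we fix $0<s\le8a$ and two families. The first, $(\gamma_i)_{i\in I}$, consists of signed measures as above. The second, $(\nu_j)_{j\in I'}$, consists of packets of scale $s$. We assume that every $v\in V$ carries at least one packet and $\lesssim1$ members of each family. Define
\[
Lu=\big(a^{d/2}s^{-1}[u,\gamma_i]\big)_{i},\qquad L'u=\big(a^{d/2}s^{-1}[u,\nu_j^p-\nu_j]\big)_{j,p}.
\]
By \eqref{E:pairing} and Lemma \ref{L:local}(1),
\begin{equation}\label{E:upper}
\norm{Lu}+\norm{L'u}\lesssim\norm{u}_*.
\end{equation}
The following lower bound is of the same type as the sampling theorems in \cite{Pe}. It is important that it is uniform in $s$.

\begin{lemma}\label{L:frame}
There is an integer $N\lesssim1$ such that, if $\eps$ is small, then $\norm{u}\lesssim\norm{L'u}$ for all band-limited $u$.
\end{lemma}

\begin{proof}
Let $h_v$ be as in Lemma \ref{L:local}(3) and let $\nu$ be one of the packets at $v$. Follow the coordinate gradient of $h_v$ from the centre of the box, for arc length $s/(4H)$. The path stays in the box, and $h_v$ increases along it by an amount $\delta\gtrsim s|Jh_v|_v$. On each sub-box the oscillation of $h_v$ is $\lesssim s|Jh_v|_v/N$, which is at most $\delta/4$ for a suitable $N\lesssim1$. The sub-boxes $p,p'$ containing the ends of the path then satisfy $|\nu^p(h_v)-\nu^{p'}(h_v)|\ge\delta/2$. By \eqref{E:pairing},
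\[
|Jh_v|_v\lesssim s^{-1}\max_p|[Jh_v,\nu^p-\nu]|\lesssim s^{-1}\max_p|[u,\nu^p-\nu]|+|u-Jh_v|_v.
\]
The right hand side therefore also bounds $|u|_v$. Squaring and summing over $v$ gives
\[
\norm{u}^2\lesssim a^d\sum_v|u|_v^2\lesssim\norm{L'u}^2+\eps^2\norm{u}^2,
\]
and the last term can be absorbed when $\eps$ is small.
\end{proof}

\subsection{Compensating for random signs}\label{ss:step}

Let $P$ be the spectral projection onto $\{D\le\Lambda\}$.

\begin{proposition}\label{P:step}
If $\eps$ is small, there are centred, pairwise uncorrelated random signs $(\xi_i)_{i\in I}$ and random numbers $w_{j,p}$ with $|w_{j,p}|\lesssim\eps^{1/4}$ such that the signed measure
\[
\zeta=\sum_i\xi_i\gamma_i+\sum_{j,p}w_{j,p}(\nu_j^p-\nu_j)
\]
satisfies
\[
\E\zeta(f)=0,\qquad\E\zeta(f)^2\lesssim s^2a^{-d}\norm{(1-P)Jf}_*^2,\qquad f\in C_c^\infty(X).
\]
They depend measurably and equivariantly on the two families and on fresh labels.
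\end{proposition}

\begin{proof}
\emph{Step 1: the compensating operator.} Fix an even smooth function $\psi:\R\to[0,1]$ which equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Put $\Psi=\psi(D/\Lambda)$ and
\[
\Gamma=1-\Psi^2+(L'\Psi)^*(L'\Psi).
\]
Since $\langle\Gamma u,u\rangle=\norm{u}^2-\norm{\Psi u}^2+\norm{L'\Psi u}^2$, Lemma \ref{L:frame} and \eqref{E:upper} give $\alpha\le\Gamma\le\alpha^{-1}$ for some $\alpha\in(0,1)$ with $\alpha^{-1}\lesssim1$. Define
\[
T=-(L'\Psi)\,\Gamma^{-1}(L\Psi)^*.
\]
If $Pu=u$, then $\Psi u=u$ and $\Gamma u=(L'\Psi)^*L'u$, so that $T^*L'u=-Lu$. Thus
\begin{equation}\label{E:cancel}
(L+T^*L')P=0.
\end{equation}

\emph{Step 2: decay of its rows.} We regard each coordinate of the sequence spaces as located at the corresponding point of $V$. An operator has \emph{propagation} at most $r$ if it enlarges supports by at most $r$. Call an operator $Y$ \emph{quasi-local} if $\norm{Y}\lesssim1$ and, for all $q,t\ge1$, there is an operator $Y_t$ of propagation at most $t/\Lambda$ with $\norm{Y-Y_t}\lesssim t^{-q}$. Here the constant $C$ in the notation $\lesssim$ may depend on $q$. Sums, products and adjoints of quasi-local operators are quasi-local.

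The operator $\cos(rD)$ has propagation at most $|r|$, by finite propagation speed for the wave equation \cite{Ch,CGT}. Let $\psi_t$ be obtained from $\psi$ by smoothly cutting off its Fourier transform to $[-t,t]$. Then $\psi_t(D/\Lambda)$ has propagation at most $t/\Lambda$, and $\sup_x(1+x^2)^d|\psi(x)-\psi_t(x)|=O(t^{-q})$ for every $q$. The balls $B_v$ have radius at most $1/\Lambda$, so \eqref{E:upper} shows that $\Psi$, $L\Psi$, $L'\Psi$ and $\Gamma$ are quasi-local.

The inverse is handled by a Neumann series, as in \cite{Ja}. We have $\Gamma^{-1}=\alpha\sum_{n\ge0}Y^n$, where $Y=1-\alpha\Gamma$ has norm at most $1-\alpha^2$. For $t$ larger than some $t_o\lesssim1$ we have $\norm{Y_t}\le1-\alpha^2/2$. The operator $\alpha\sum_{n\le t}Y_t^n$ has propagation at most $t^2/\Lambda$, and its distance to $\Gamma^{-1}$ is
\[
\lesssim\norm{Y-Y_t}+(1-\alpha^2/2)^t\lesssim t^{-q}.
\]
For $t\le t_o$ the zero operator is a sufficient approximation. As $q$ is arbitrary, $\Gamma^{-1}$ is quasi-local, and hence so is $T$.

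Let $y_{j,p}\in\ell^2(I)$ be the row of $T$ with index $(j,p)$. By \eqref{E:pairing} and Lemma \ref{L:local}(2), the functional $u\mapsto(L'\Psi u)_{j,p}$ has norm $\lesssim\eps$, so $\norm{y_{j,p}}\lesssim\eps$. Put $R_k=b^k/\Lambda$, and let $y_{j,p}^k$ be the restriction of $y_{j,p}$ to the indices whose distance to $j$ lies in $(R_{k-1},R_k]$, or in $[0,R_0]$ if $k=0$. By quasi-locality,
\begin{equation}\label{E:rows}
\norm{y_{j,p}^k}\lesssim\min\{\eps,b^{-4k}\}\le\eps^{3/4}b^{-k}.
\end{equation}

\emph{Step 3: the signs.} Take the normalizations of the non-zero vectors $y_{j,p}^k$ as the forms of level $k$. By \eqref{E:vol}, a ball of radius $R_{k+1}$ contains at most $C(R_{k+1}/a)^d\exp(CR_{k+1})$ points of $V$. As $R_{k+1}=b^{k+1}a/\eps$, the logarithm of this number is $\lesssim b^k/\eps$. We therefore have a $(1/\Lambda,\beta)$-system with $\beta\lesssim1/\eps$. Let $\xi$ be given by Theorem \ref{T:balance} and put $w_{j,p}=\langle y_{j,p},\xi\rangle$. By \eqref{E:rows}, almost surely
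\[
|w_{j,p}|\le\sum_{k\ge0}|\langle y_{j,p}^k,\xi\rangle|\lesssim\sum_{k\ge0}\eps^{3/4}b^{-k}(b^k/\eps)^{1/2}\lesssim\eps^{1/4}.
\]
For $f\in C_c^\infty(X)$ the sequences $LJf$ and $L'Jf$ have finite support, and \eqref{E:pairing} and \eqref{E:cancel} give
\[
\zeta(f)=sa^{-d/2}\big\langle(L+T^*L')Jf,\xi\big\rangle=sa^{-d/2}\big\langle(L+T^*L')(1-P)Jf,\xi\big\rangle.
\]
The signs are centred and uncorrelated, so the Proposition follows from \eqref{E:upper}.
\end{proof}

\subsection{Proof of Theorem \ref{T:sampling}}\label{ss:iterate}

Let the first team consist of the first particle at each $v$, and the second team of all other particles. Put $s_n=8aM^{-n}$. At the start of \emph{cycle} $n\ge0$, all particles will carry packets of scale $s_n$. In the first half of the cycle we refine the first team to scale $s_{n+1}$, while the second team compensates at scale $s=s_n$. In the second half we refine the second team, while the first compensates at scale $s=s_{n+1}$.

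\emph{A half-cycle.} Let $\nu_j$ be the packets of the compensating team at the start of the half-cycle. We perform $d\lceil2H\log M\rceil\lesssim1$ rounds. In each round, let $I$ be the set of particles in the team being refined whose box has a side longer than $s_{n+1}$. For $i\in I$, cut the box across the first such side into two boxes of equal mass, and let $\nu_i^+,\nu_i^-$ be the normalized restrictions of the current measure $\nu_i$. Then $\nu_i^\pm=\nu_i\pm\gamma_i$, where $\gamma_i=(\nu_i^+-\nu_i^-)/2$. Apply Proposition \ref{P:step}, conditionally on the past, to $(\gamma_i)$ and $(\nu_j)$. Replace $\nu_i$ by $\nu_i+\xi_i\gamma_i$, and add $\sum_pw_{j,p}(\nu_j^p-\nu_j)$ to the measure of particle $j$.

\emph{The measures remain packets.} By the bound $H$ on the density ratio, both parts of a cut side have relative length between $1/(2H)$ and $1-1/(2H)$. So after the last round, all sides in the refined team lie in $[s_{n+1}/(2H),s_{n+1}]$.

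At each moment of the half-cycle, a compensating particle carries a measure $g\nu_j$ of mass one on its original box, where
\[
g=1+\sum_p\widetilde w_{j,p}\Big(\frac{\theta_p}{\nu_j(\theta_p)}-1\Big)
\]
and $\widetilde w_{j,p}$ is the sum of the $w_{j,p}$ over the rounds so far. By \eqref{E:tent} we have $|g-1|\lesssim\eps^{1/4}$ and $\Lip(g)\lesssim\eps^{1/4}/s$. We fix $\eps$ so small that Proposition \ref{P:step} applies, that $g\ge1/2$, and that $\Lip(\log g)\le1/(4\sqrt d\,s)$. This choice does not depend on $n$.

A particle compensates at most once at each scale. Its density is thus a constant multiple of a restriction of its initial density, times at most one factor $g$ for each of the scales $s_0,\dots,s_k$, where its current box has sides at most $s_k$. On this box, the logarithm of the product of these factors oscillates by at most $\sum_{k'\le k}s_k/(4s_{k'})\le1/2$. The density ratio is therefore at most $\e^{1/2}H_o<H$, and the construction can be continued indefinitely.

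\emph{The limit.} The boxes of particle $i$ shrink to a point $x_i$, and we put $\eta=\sum_i\delta_{x_i}$. This is an equivariant function of $F$ and the marked Poisson process. Each $v$ contributes $q_v$ points in $B_v$, which gives the last assertion of the Theorem.

To see that $\eta$ is simple, consider two particles $i\ne j$ in cycle $n$. Suppose that they belong to the same team. As the signs are centred and uncorrelated, $\nu_i\otimes\nu_j$ is a martingale while this team is refined. It initially gives mass at most $1/2$ to the pairs at distance at most $2H's_{n+1}$, by \eqref{E:M}, and it finally gives them mass one if the two boxes meet. If the teams are different, then during the second half of the cycle one box is fixed with sides at most $s_{n+1}$, and the same argument applies to the measure of the other particle. In both cases, the conditional probability that the boxes still meet after the cycle is at most $1/2$. Hence $x_i\ne x_j$ almost surely.

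\emph{The spectral measure.} Let $f\in C_c^\infty(X)$. The integral of $f$ against the sum of the measures of all particles is a bounded martingale, indexed by the rounds, which starts at $\int fF\,dm_X$ and converges to $\eta(f)$. Thus $\E(\eta\mid F)=Fm_X$, and consequently $\sigma_\eta=\sigma_{Fm_X}+\sigma_{\eta-Fm_X}$. The increments are the variables $\zeta(f)$ of Proposition \ref{P:step} and $\sum_ns_n^2<+\infty$, so
\[
\E\Big(\eta(f)-\int fF\,dm_X\Big)^2\le C_\iota\norm{(1-P)Jf}_*^2
\]
with a constant depending on $X$ and $\iota$. For radial $f$, the right hand side is at most
\[
C_\iota'\int_{|\lambda|\ge\Lambda/2}|\widehat f(\lambda)|^2(1+|\lambda|)^{4d+2}\,d\sP(\lambda).
\]
This is immediate in the sparse regime. In the dense regime we use that $\dd$ intertwines $\Delta$ with the Hodge Laplacian, and that $|\rho|^2+|\lambda|^2>\Lambda^2$ implies $|\lambda|\ge\Lambda/2$. By Lemma \ref{L:compare}, $\sigma_{\eta-Fm_X}=S_o\sP$, where $S_o$ is locally bounded and vanishes for $|\lambda|<\Lambda/2$.

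\emph{The size of the gap.} In the dense regime, $\eps$ can be taken to be a constant $\eps_o(X)$. This covers all $a\le a_o:=\eps_o/(1+2|\rho|)$, and then $\Lambda=\eps_o/a\ge C^{-1}\iota^{1/d}$ by \eqref{E:vol}. For $a>a_o$ we use the sparse regime with $\eps=\e^{-C_1a}$, where $C_1=C_1(X)$ is large. Then $\e^{-(C_1+1)a}\le\Lambda\le1$, while \eqref{E:vol} gives $\iota\le C\e^{-|\rho|a}$. Hence $\Lambda\ge C^{-1}\iota^\kappa$ with $\kappa=(C_1+1)/|\rho|$. In both cases $\Lambda/2\ge\Lambda(\iota)$ for a suitable $c=c(X)>0$. \qed

\section{Structure factors at low frequencies}\label{S:prescribed}

By Theorem \ref{T:sampling}, in order to prescribe a structure factor it suffices to construct a bounded random function with a given spectral measure. We do this in the first Subsection by a second application of the balancing theorem. In the second Subsection we bound the gap from above.

\subsection{Bounded random functions with prescribed spectrum}

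\begin{lemma}\label{L:field}
Let $0<\Lambda\le\Lambda_1$, and let $\phi:\fa^*\to\R$ be even, Weyl invariant and supported in $\{|\lambda|\le2\Lambda\}$, with $|\phi|\le A$ and $\Lip(\phi)\le A/\Lambda$. Then there is a centred random function $F_o$ which is a Poisson factor, such that $\sigma_{F_om_X}=\phi^2\sP$ and $|F_o|\le CA\Lambda$, where $C=C(X,\Lambda_1)$.
\end{lemma}

\begin{proof}
In this proof, constants may depend on $\Lambda_1$. Put $R_k=b^k/\Lambda$. Take a real, rotation invariant Schwartz function $\gamma$ on $\fa^*$ with integral one, whose Euclidean Fourier transform is supported in the unit ball. Let $\phi_k$ be the convolution of $\phi$ with $R_k^l\gamma(R_k\,\cdot)$. For every $q$,
\[
|\phi_k(\lambda)-\phi(\lambda)|\le C_qAb^{-k}(1+|\lambda|/\Lambda)^{-q}.
\]
By the Paley--Wiener Theorem \cite[Chapter IV, Section 7]{He}, $\phi_k$ is the spherical transform of a smooth radial function $h_k$ supported in $B_{R_k}$. Its kernel is real and symmetric, because $\phi_k$ is real and even. Put $f_0=h_0$ and $f_k=h_k-h_{k-1}$ for $k\ge1$. By \eqref{E:planch},
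\[
\norm{(1+\Delta)^df_k}\le Ce_k,\qquad\text{where }e_k=Ab^{-k}\Lambda^{3/2}.
\]
Let $V$ be a net as in Lemma \ref{L:net} with $a=1$, and let $\iota_V$ be its intensity. By \eqref{E:elliptic} we have $\sum_{v\in V}f_k(x,v)^2\le Ce_k^2$ for all $x$, and $|\dd f_k|\le Ce_k$. For any signs $\xi_v$, the function
\[
x\longmapsto\sum_v\xi_vf_k(x,v)
\]
is therefore Lipschitz with constant $e_k\exp(C_2R_k)$, for some constant $C_2$. Fix an $\exp(-C_2R_k)$-dense subset of $B_1$ with at most $\exp(CR_k)$ points, and translate it by all the frames $g_v$. For the resulting points $x$, take the normalizations of the non-zero vectors $(f_k(x,v))_{v\in V}$ as forms of level $k$. This is a $(1/\Lambda,C/\Lambda)$-system, so the signs from Theorem \ref{T:balance} satisfy
\[
\sup_{x\in X}\Big|\sum_v\xi_vf_k(x,v)\Big|\le Ce_k(b^k/\Lambda)^{1/2}=CA\Lambda b^{-k/2}.
\]
Hence $F_o=\iota_V^{-1/2}\lim_k\sum_v\xi_vh_k(\cdot,v)$ exists as a uniform limit, and $|F_o|\le CA\Lambda$. Given $V$, the signs are centred and uncorrelated. So $F_o$ is centred, and for radial $f\in C_c(X)$ Campbell's formula gives
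\[
\E\Big|\int fF_o\,dm_X\Big|^2=\lim_{k\to\infty}\norm{f*h_k}^2=\int|\widehat f|^2\phi^2\,d\sP.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:prescribed}]
Let $\Lambda\le\Lambda_1$, and apply Lemma \ref{L:field} to $\phi(\lambda)\psi(|\lambda|/\Lambda)$, with $\psi$ as in Subsection \ref{ss:step}. The constant $A$ can be chosen depending only on $\phi$ and $\Lambda_1$. If
\[
CA\Lambda\le\sqrt\iota/2\qquad\text{and}\qquad\Lambda\le\Lambda(\iota),
\]
then Theorem \ref{T:sampling} applies to $F=\iota+\sqrt\iota F_o$. It gives a Poisson factor of intensity $\iota$ whose structure factor equals $\phi^2$ for $|\lambda|<\Lambda$. For fixed $\iota$ the two conditions hold when $\Lambda$ is small, and for fixed $\Lambda$ they hold for all large $\iota$.
\end{proof}

\subsection{Proof of Proposition \ref{P:optimal}}

We use a test function of the kind introduced by Yudin \cite{Yu}. For Euclidean bounds on the gap, see \cite{Bj1,CCV}.

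Let $\eta$ have intensity $\iota$ and gap $\Lambda$, and put $E=|\rho|^2+\Lambda^2$. Let $E_r$ be the first Dirichlet eigenvalue of $B_r$. Extend the positive first eigenfunction by zero and convolve it with a non-negative smooth radial bump supported in $B_r$. This gives a smooth radial function $f\ge0$, supported in $B_{2r}$, with $\Delta f\le E_rf$. The function $h=(E-\Delta)f$ satisfies $h\ge(E-E_r)f$ and
\[
\Cov(\eta(f),\eta(h))=\int(\Lambda^2-|\lambda|^2)|\widehat f(\lambda)|^2\,d\sigma_\eta(\lambda)\le0.
\]
Since $\eta$ is a point process, $\eta(f)^2\ge\eta(f^2)$. If $E>E_r$, we obtain
\[
(E-E_r)\,\iota\norm{f}^2\le\E\big(\eta(f)\eta(h)\big)\le\iota^2E\Big(\int f\,dm_X\Big)^2\le\iota^2E\,m_X(B_{2r})\norm{f}^2.
\]
Thus $1-E_r/E\le\iota\,m_X(B_{2r})$ for all $r>0$. For $\iota\ge1$, choose $r$ with $\iota\,m_X(B_{2r})=1/2$. Then $E\le2E_r\le Cr^{-2}\le C\iota^{2/d}$. Letting instead $\iota\to0^+$ with $r$ fixed gives $\limsup\Lambda^*(\iota)^2\le E_r-|\rho|^2$, and $E_r\to|\rho|^2$ as $r\to+\infty$. \qed

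\section{Geometric hyperuniformity}\label{S:geometric}

The first two Subsections prove Theorem \ref{T:null}, and there $X$ is any proper metric commutative space. We then determine which frequencies are detected by large balls in a symmetric space, and deduce Theorem \ref{T:rank}.

\subsection{Cancelling Poisson noise near a null set}

Let $Z\subset\cS^+$ be closed with $\sP(Z)=0$. Complex conjugation preserves $\sP$, so we may assume that it preserves $Z$. Choose conjugation invariant compact sets $Z_1\subset Z_2\subset\dots\subset Z$ such that every compact subset of $Z$ lies in one of them.

For every $j\ge1$ and $0<\eps_j\le1$, there is a radial $k_j\in C_c(X)$ with real symmetric kernel such that
\begin{equation}\label{E:kj}
0\le\widehat k_j\le1,\qquad\widehat k_j>1-2^{-j}\text{ on }Z_j,\qquad\norm{k_j}\le\eps_j.
\end{equation}
Indeed, every real conjugation invariant function in $C_0(\cS^+)$ is a uniform limit of transforms of real radial functions in $C_c(X)$. First choose such a function $\varphi_1$ with $|\widehat\varphi_1|\le1$ and $\widehat\varphi_1$ close to $1$ on $Z_j$. Then choose $\varphi_2$ with the same properties, and with $\widehat\varphi_2$ uniformly close to $0$ outside a neighbourhood of $Z_j$ of small Plancherel measure. As $\widehat\varphi_1\in L^2(\sP)$, we can take $\widehat k_j=|\widehat\varphi_1\widehat\varphi_2|^2$.

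Let $T_j$ be the operator on $L^2(X)$ with kernel $k_j$. These operators commute, and $0\le T_j\le1$.

\begin{lemma}\label{L:cancel}
Let $\delta>0$. The numbers $\eps_j$ can be chosen, depending only on $j$ and $\delta$, so that the following holds. Let $F:X\to[0,\delta]$ be measurable and let $\Pi$ be a Poisson process with intensity measure $Fm_X$. Then there is a centred random function $g$ with $|g|\le\delta/4$, depending equivariantly on $(F,\Pi)$, such that $\zeta=\Pi-(F+g)m_X$ satisfies
\[
\E\zeta(f)^2\le8\delta\big(\norm{(1-T_j)f}^2+4^{-j}\norm{f}^2\big),\qquad j\ge1,\ f\in C_c(X).
\]
\end{lemma}

\begin{proof}
Put $\delta_j=2^{-j-3}\delta$ and $\vartheta_j(t)=\delta_j\tanh(t/\delta_j)$. Then $0\le\vartheta_j'\le1=\vartheta_j'(0)$ and $|\vartheta_j''|\le1/\delta_j$. Starting from $\zeta_0=\Pi-Fm_X$, define
\[
u_j(x)=\zeta_{j-1}(k_j(x,\cdot)),\qquad g_j=\vartheta_j(u_j)-\E\vartheta_j(u_j),\qquad\zeta_j=\zeta_{j-1}-g_jm_X.
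\]
The series $g=\sum_{j\ge1}g_j$ converges uniformly, and $|g|\le\delta/4$.

Let $D_z$ denote the change of a functional of $\Pi$ when a point is added at $z$, and put $A_jf(z)=D_z\zeta_j(f)$, so that $A_0$ is the identity. The Poincar\'e inequality for Poisson processes \cite[Theorem 18.7]{LP} states that $\Var(Y)\le\E\int(D_zY)^2F(z)\,dm_X(z)$ for square-integrable functionals $Y$. Thus
\begin{equation}\label{E:poincare}
\E\zeta_j(f)^2\le\delta\,N_j(f)^2,\qquad\text{where }N_j(f)=\big(\E\norm{A_jf}^2\big)^{1/2}.
\end{equation}
We prove by induction that, for suitable $\eps_j$,
\begin{equation}\label{E:induct}
\norm{A_j}\le3^j\qquad\text{and}\qquad N_j(f)\le N_{j-1}((1-T_j)f)+2^{-j}\norm{f}.
\end{equation}
Consider the kernel
\[
h_j(x,z)=D_zu_j(x)=\big(A_{j-1}k_j(x,\cdot)\big)(z)=k_j(x,z)-\sum_{i<j}T_j(D_zg_i)(x).
\]
The middle expression gives $\norm{h_j(x,\cdot)}\le3^{j-1}\eps_j$. Since $|D_zg_i|\le|h_i(\cdot,z)|$, the last expression gives $\norm{h_j(\cdot,z)}\le2^{j-1}$ by induction. By Taylor's formula, $D_zg_j(x)$ differs from $\vartheta_j'(u_j(x))h_j(x,z)$ by at most $h_j(x,z)^2/\delta_j$. Therefore
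\[
A_jf=A_{j-1}\big(f-T_j(\vartheta_j'(u_j)f)\big)+Y_jf,
\]
where $\norm{Y_j}\le6^{j-1}\eps_j/\delta_j$ by the Schur test. If $\norm{Y_j}\le1$, this gives the first part of \eqref{E:induct}. By \eqref{E:poincare} we have $\E u_j(x)^2\le9^{j-1}\delta\eps_j^2$, and hence
\[
\E\norm{(1-\vartheta_j'(u_j))f}^2\le9^{j-1}\delta\,\eps_j^2\,\delta_j^{-2}\norm{f}^2.
\]
The second part of \eqref{E:induct} follows when $(9^{j-1}\sqrt\delta+6^{j-1})\eps_j/\delta_j\le2^{-j}$, which also ensures $\norm{Y_j}\le1$.

The operators $1-T_j$ are commuting contractions, so iterating \eqref{E:induct} first gives $N_j(f)\le2\norm{f}$ for all $j$. For $n\ge j$ it then gives
\[
N_n(f)\le N_{j-1}\big((1-T_j)\cdots(1-T_n)f\big)+2^{1-j}\norm{f}\le2\norm{(1-T_j)f}+2^{1-j}\norm{f}.
\]
We conclude by \eqref{E:poincare}, letting $n\to+\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{T:null}}

We realize each correction as the intensity of a further Poisson process. Put $\delta^{(n)}=2^{-n}\iota$ and $F_0=\iota/2$. Suppose that $F_n:X\to[0,\delta^{(n)}]$ has been constructed. Take a fresh Poisson process on $X\times[0,\delta^{(n)}]$, and let $\Pi_n$ be the projection to $X$ of its points below the graph of $F_n$. Let $g^{(n)}$ and $\zeta^{(n)}$ be given by Lemma \ref{L:cancel}, applied conditionally on the past, and put
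\[
F_{n+1}=\delta^{(n)}/4-g^{(n)}\in[0,\delta^{(n+1)}].
\]
The process $\eta=\sum_{n\ge0}\Pi_n$ is a Poisson factor. It is contained in a Poisson process of intensity $2\iota$, so it is locally square-integrable, and it is simple if $m_X$ has no atoms. Since
\[
\zeta^{(n)}=\Pi_n+(F_{n+1}-F_n-\delta^{(n)}/4)m_X,
\]
we have $\eta-\iota m_X=\sum_n\zeta^{(n)}$. The terms are martingale differences, so $\eta$ has intensity $\iota$ and $\sigma_\eta=\sum_n\sigma_{\zeta^{(n)}}$.

By Lemmas \ref{L:cancel} and \ref{L:compare}, the measure $\sigma_{\zeta^{(n)}}$ has a density with respect to $\sP$ that is bounded by $16\delta^{(n)}$. For every $j$ it is bounded by $16\cdot4^{-j}\delta^{(n)}$ on a neighbourhood of $Z_j$, by \eqref{E:kj}. Given a compact subset of $Z$, we use the first bound for the tail of the sum over $n$, and the second bound with a large $j$ for the finitely many remaining terms. \qed

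\subsection{The spectrum of a large ball}

Let $X$ again be a symmetric space of non-compact type. By the Plancherel formula,
\[
\varpi_r=\frac{|\widehat\chi_{B_r}|^2}{m_X(B_r)}\,\sP
\]
is a probability measure on $\cS^+$.

\begin{lemma}\label{L:cauchy}
As $r\to+\infty$, the measures $\varpi_r$ converge weakly to the image $\varpi$ of the Cauchy distribution $dt/(\pi(1+t^2))$ under the map $t\mapsto\omega_{t\rho}$.
\end{lemma}

\begin{proof}
Fix $y\in X$. By spherical inversion, $\int\omega(y)\,d\varpi_r(\omega)$ is the probability that a uniform random point $x\in B_r$ lies in $B_r(y)$. Write $x=k\exp(Y).x_o$, where $k$ is uniform in $K$ and $Y$ is an independent point of the positive Weyl chamber with $|Y|\le r$. The density of $Y$ is proportional to $\prod_{\alpha>0}(2\sinh\alpha(Y))^{m_\alpha}$. This product is at most $\e^{2\rho(Y)}$, and it is asymptotic to $\e^{2\rho(Y)}$ in a cone around the unit vector $Y_\rho$ dual to $\rho$. Hence $Y/|Y|\to Y_\rho$ in probability. By \eqref{E:vol}, $r-|Y|$ converges in law to an exponential variable with rate $2|\rho|$.

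It follows that $\dist(y,x)-|Y|$ converges in probability to the value at $y$ of the Busemann function of the ray $t\mapsto k\exp(tY_\rho).x_o$, which is $-\rho(\cA(k^{-1}.y))/|\rho|$. Now $x\in B_r(y)$ if and only if $\dist(y,x)-|Y|\le r-|Y|$, so
\[
\lim_{r\to+\infty}\int\omega(y)\,d\varpi_r(\omega)=\int_K\min\big\{1,\e^{2\rho(\cA(k^{-1}.y))}\big\}\,dm_K(k).
\]
For real $z$ we have
\[
\min\{1,\e^{2z}\}=\e^{z-|z|}=\int_\R\e^{(1+it)z}\frac{dt}{\pi(1+t^2)},
\]
and so by \eqref{E:HC} the limit equals $\int\omega(y)\,d\varpi(\omega)$. By dominated convergence, $\varpi_r(\widehat f)\to\varpi(\widehat f)$ for all radial $f\in C_c(X)$. These transforms are dense in $C_0(\cS^+)$ and $\varpi$ is a probability measure, so the convergence is weak.
\end{proof}

\subsection{Proof of Theorem \ref{T:rank}}

Suppose that the rank is at least two. Then $Z=\{\omega_{t\rho}:t\in\R\}$ is a closed $\sP$-null set. Let $\eta$ be the process from Theorem \ref{T:null}. It is spectrally hyperuniform since $\omega_0\in Z$. Given $\delta>0$, choose a compact subset of $Z$ of $\varpi$-measure at least $1-\delta$, and an open neighbourhood of it on which $S\le\delta$ almost everywhere. By Lemma \ref{L:cauchy},
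\[
\limsup_{r\to+\infty}\frac{\NV_\eta(r)}{m_X(B_r)}=\limsup_{r\to+\infty}\,\iota\int S\,d\varpi_r\le\iota\delta(1+\norm{S}_\infty).
\]
Thus $\eta$ is geometrically hyperuniform.

Suppose that the rank is one. The following argument is that of \cite{BB1} for real hyperbolic spaces. Every element of $\cS^+$ is of the form $\omega_\lambda$ with $\lambda$ real or purely imaginary. For imaginary $\lambda$, including $\lambda=0$, we have $\omega_\lambda\ge\omega_0\ge\e^{-|\rho|t}$ at distance $t$ from $x_o$. Hence $|\widehat\chi_{B_r}(\lambda)|^2/m_X(B_r)$ is bounded away from zero for large $r$. For real $\lambda\ne0$, we integrate the Harish-Chandra expansion $\omega_\lambda=2\e^{-|\rho|t}(\mathrm{Re}(\mathbf c(\lambda)\e^{i\lambda t})+o(1))$ to obtain
\[
\frac{|\widehat\chi_{B_r}(\lambda)|^2}{m_X(B_r)}=C\Big(\mathrm{Re}\,\frac{\mathbf c(\lambda)\e^{i\lambda r}}{|\rho|+i\lambda}\Big)^2+o(1),
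\]
where $C>0$ and $\mathbf c(\lambda)\ne0$. In both cases the Ces\`aro averages in $r$ have a positive lower limit.

A point process $\eta$ has $\sigma_\eta\ne0$, because the integer $\eta(B_r)$ has mean in $(0,1)$ for small $r$. Fatou's Lemma now gives
\[
\liminf_{R\to+\infty}\frac1R\int_1^R\frac{\NV_\eta(r)}{m_X(B_r)}\,dr>0,
\]
so $\eta$ is not geometrically hyperuniform. \qed

\end{document}
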